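\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\LL}{\mathbb L}

\title[Boston's unramified conjecture in families]
{On Boston's Unramified Conjecture for $\operatorname{GL}_2$ over $K(t)$ and Curves of Small Genus}
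\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80; Secondary 14F30, 14H30}
\keywords{Fontaine--Mazur conjecture, arithmetic local systems, $F$-isocrystals, companions}

\begin{document}
\begin{abstract}
Let $p$ be any prime and $K$ any number field. Let $U$ be a curve over $K$ of genus at most one with any number of punctures, or a proper curve of genus two. We prove that a finitely ramified representation of $\pi_1(U)$ into $\GL_2$ of a pro-$p$ ring has finite geometric image as soon as the inertia groups above $p$ have finite image on one fibre. This is the geometric part of Boston's unramified Fontaine--Mazur conjecture for $\GL_2$ over $K(t)$. There is no parity, self-duality or residual hypothesis. We also prove a finite image theorem in arbitrary dimension when the local monodromies have few distinct eigenvalues. The proofs use no modularity theorem over number fields. They rest on a criterion for an $F$-isocrystal over a prime field to be isoclinic. The conjecture for representations of $G_K$ itself remains open.
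\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Two-dimensional representations in families}
Fix a prime $p$. A \emph{pro-$p$ ring} is a commutative local ring which is Noetherian and complete, and whose residue field is a finite extension of $\F_p$. Write $G_K$ for the absolute Galois group of a number field $K$, and $G_{K,S}$ for its largest quotient unramified outside a finite set of places $S$. The following is due to Fontaine and Mazur \cite[Conjecture~5a]{FM} for $p$-adic coefficients, and to Boston \cite[Conjecture~2]{Boston} in general.

\begin{conjecture}\label{conj:boston}
If no place in $S$ divides $p$, then continuous representations of $G_{K,S}$ into $\GL_n(A)$, with $A$ a pro-$p$ ring, have finite image.
\end{conjecture}

For totally odd two-dimensional representations of totally real fields, this is known under residual hypotheses \cite{AC,PS}. Building on Zhang \cite{Zhang}, Luo \cite{Luo} removed these hypotheses for $K=\Q$ and $p>2$. These proofs pass through holomorphic forms of weight one. They therefore do not reach even representations, general representations of fields with a complex place, or higher dimensions. There the known results concern special situations; see for instance \cite{Ohkubo}.

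We study the conjecture for representations that vary in an algebraic family. Let $U$ be a smooth geometrically connected variety over $K$. The \emph{geometric image} of a representation $\rho$ of $\pi_1(U)$ is $\rho(\pi_1(U_{\overline K}))$. Its \emph{fibre} at a closed point $x$ is the resulting representation $\rho_x$ of $G_{K(x)}$.

\begin{definition}\label{def:type}
Let $A$ be a pro-$p$ ring or $\Qb_p$. A continuous representation $\rho:\pi_1(U)\to\GL_n(A)$ is \emph{of unramified type} if
\begin{enumerate}
\item[(i)] it factors through $\pi_1(\cU)$ for some smooth $\cO_K$-scheme $\cU$ of finite type with generic fibre $U$;
\item[(ii)] for some closed point $x$, the inertia groups of $K(x)$ at all places above $p$ have finite image under $\rho_x$.
\end{enumerate}
\end{definition}

One expects such a representation to have finite image. For $p$-adic coefficients this is the analogue of Conjecture~\ref{conj:boston} within the relative Fontaine--Mazur conjecture of Liu and Zhu \cite{LZ}; see also \cite{Petrov}. By the genus of a curve we mean that of its smooth compactification. Our main result is as follows.

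\begin{theorem}\label{thm:main}
Let $p$ be a prime, $K$ a number field and $A$ a pro-$p$ ring. Let $U$ be a smooth geometrically connected curve over $K$ such that
\begin{enumerate}
\item[(i)] $U$ has genus at most one, or
\item[(ii)] $U$ is proper of genus two.
\end{enumerate}
Then every representation $\rho:\pi_1(U)\to\GL_2(A)$ of unramified type has finite geometric image.
\end{theorem}

\begin{corollary}\label{cor:rational}
Let $U$ be a dense open subset of $\PP^m_K$, and let $\rho:\pi_1(U)\to\GL_2(\Qb_p)$ be geometrically irreducible and of unramified type. Then $\rho$ has finite image.
\end{corollary}

Thus a two-dimensional $p$-adic representation of $G_{K,S}$ satisfies Conjecture~\ref{conj:boston} whenever it is a fibre of a finitely ramified, geometrically irreducible family over an open subset of $\PP^m_K$. This holds for every signature of $K$ and every action of the complex conjugations.

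These results fall short of Conjecture~\ref{conj:boston} itself. They say nothing about a representation of $\pi_1(U)$ that factors through $G_K$, and we do not know how to place a given Galois representation in a family.

\subsection{Representations of arbitrary dimension}
The method is not confined to $\GL_2$.

\begin{theorem}\label{thm:higher}
Let $p$ be a prime, $K$ a number field, and $U\subset\PP^1_K$ a dense open subset with $r$ geometric punctures. Let $\rho:\pi_1(U)\to\GL_n(\Qb_p)$ be geometrically irreducible and of unramified type. Let $w_s$ be the number of distinct eigenvalues of the local monodromy at the $s$-th puncture. If
\[
\sum_{s=1}^r\Bigl(1-\frac1{w_s}\Bigr)\leq2,
\]
then $\rho$ has finite image.
\end{theorem}

The cases of equality are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. They include local systems that are not rigid in the sense of Katz \cite{KatzRigid}, and they occur in every dimension $n\geq2$. For example, the $n$-dimensional Heisenberg representation of a once-punctured elliptic curve descends to $\PP^1$ with type $(2,2,2,2)$.

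\begin{corollary}\label{cor:three}
Let $U=\PP^1_K\setminus\{0,1,\infty\}$ and $n\leq3$. Every geometrically irreducible representation $\pi_1(U)\to\GL_n(\Qb_p)$ of unramified type has finite image.
\end{corollary}

The closest earlier results in the relative setting known to us are these. Katz \cite{KatzRigid} showed that quasi-unipotent rigid local systems on $\PP^1$ come from geometry. Landesman and Litt \cite{LaLi} proved finiteness for arithmetic local systems of rank less than $\sqrt{g+1}$ on the \emph{generic} curve of genus $g$. Snowden--Tsimerman \cite{ST} and Krishnamoorthy--Yang--Zuo \cite{KYZ} treated rank two systems with infinite monodromy at a puncture, assuming that all Frobenius traces lie in one number field.

\subsection{\texorpdfstring{$F$}{F}-isocrystals over the prime field}
We reduce $\rho$ modulo a prime $\ell\neq p$ that splits completely in $K$. By the theorems of Lafforgue and Abe, the geometric image is finite if all crystalline companions of the reduction have slope zero. This route to finite monodromy is well known; compare \cite{Koshikawa,EG}. The difficulty is to turn a hypothesis at $p$ into information about slopes at $\ell$.

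Class field theory does this for characters. In particular, the determinant of Frobenius on each eigenspace of each local monodromy is a root of unity. The new point, Theorem~\ref{thm:isoclinic}, is that over the prime field these determinants can force the slopes to vanish everywhere. We compare a lattice with its image under Frobenius, using two filtrations in the manner of Mazur \cite{Mazur}. The condition on determinants makes the total degree of these filtrations independent of the choice of parabolic weights, so we may choose different weights for each.

Our choices of weights have precedents. In rank two, Loray and Saito \cite{LS} showed that an indecomposable quasi-parabolic bundle on $\PP^1$ is stable for suitable weights. The types in Theorem~\ref{thm:higher} are those of the domestic and tubular weighted projective lines of Geigle and Lenzing \cite{GL}. The passage from genus two to genus zero uses a theorem of Goldman \cite{Goldman}, and parallels the two-generator argument in \cite[Section~4]{Luo}.

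\subsection{Organization and notation}
Section~\ref{sec:inputs} assembles what we need from $p$-adic Hodge theory, class field theory and the theory of companions. Section~\ref{sec:iso} proves the criterion for $F$-isocrystals. Section~\ref{sec:proofs} deduces the results stated above.

Curves are smooth, and are geometrically connected unless they arise as auxiliary covers. A continuous representation of a profinite group over $\Qb_p$ is conjugate to one over the integers of a finite extension of $\Q_p$, and we use this silently. If a group $\Gamma$ acts on a curve, $\Gamma_y$ is the stabilizer of a point $y$. For a character $\psi$ of $\Gamma_y$, a superscript $\psi$ denotes the isotypic part.

\section{Arithmetic inputs}\label{sec:inputs}

In this section $U$ is a curve over $K$ with smooth compactification $X$. Replacing $K$ by a finite extension preserves both Definition~\ref{def:type} and the geometric image. We use class field theory in the following form: a finitely ramified $p$-adic character of $G_K$ has finite order if it has finite image on all inertia groups above $p$.

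\begin{lemma}\label{lem:reduction}
Let $\rho$ be of unramified type. For all but finitely many primes $v$ of $K$, the restriction of $\rho$ to the fibre of $\cU$ at $v$ has the same geometric image as $\rho$, up to conjugacy.
\end{lemma}
\begin{proof}
The image of $\rho$ has an open pro-$p$ subgroup. So for almost all $v$ its order is prime to the residue characteristic $\ell$, and $(X,X\setminus U)$ has good reduction at $v$. Specialization is then an isomorphism on the prime-to-$\ell$ geometric fundamental groups \cite[XIII, \S2]{SGA1}.
\end{proof}

\begin{lemma}\label{lem:solvable}
Let $\rho$ be of unramified type. If its geometric image has an open solvable subgroup, then the geometric image is finite. If $A=\Qb_p$, then $\det\rho$ always has finite order.
\end{lemma}
\begin{proof}
We may assume that the point $x$ of Definition~\ref{def:type} is rational. The geometric image $H$ is topologically finitely generated. Let $H'$ be an open characteristic pro-$p$ subgroup of $H$, and put $T=(H')^{\mathrm{ab}}\otimes_{\Z_p}\Q_p$. The group $G_K$ acts on $T$ through conjugation by $\rho_x$, so $\det T$ has finite order by class field theory.

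On the other hand, $T$ is a quotient of $H_1(U'_{\overline K},\Q_p)$, where $U'\to U$ is the cover defined by $H'$ and $x$. By Weil's theorem, the eigenvalues on this space of an arithmetic Frobenius at a good prime of norm $q$ have absolute value $q^{1/2}$ or $q$. Hence $T=0$, and the closed commutator subgroup of $H'$ is open. By iteration, every term of the closed derived series of $H'$ is open. Choosing $H'$ solvable proves the first assertion.

In particular $\det\rho$ has finite geometric image. Since $\det\rho_x$ has finite order, so does $\det\rho$.
\end{proof}

\begin{theorem}\label{thm:LZ}
Let $Y$ be a curve over a finite extension of $\Q_p$, and let $\rho$ be a continuous representation of $\pi_1(Y)$ over $\Qb_p$. If inertia has finite image on the fibre at one closed point, then it has finite image on the fibre at every closed point.
\end{theorem}
\begin{proof}
View $\rho$ as a $\Q_p$-local system. The given fibre is de Rham with all Hodge--Tate weights zero. By \cite[Theorem~1.3]{LZ}, so is every fibre. Such a representation has finite inertia image by Sen's theorem \cite{Sen}.
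\end{proof}

\begin{lemma}\label{lem:cover}
Let $\rho:\pi_1(U)\to\GL_n(\Qb_p)$ be of unramified type. After enlarging $K$, there is a geometrically connected Galois cover of smooth projective curves $\pi:Y\to X$, with group $\Gamma$ and \'etale over $U$, such that:
\begin{enumerate}
\item[(i)] all points of $Z=\pi^{-1}(X\setminus U)$ are rational over $K$;
\item[(ii)] $\pi^*\rho$ extends to a representation of $\pi_1(Y)$, whose image consists of matrices congruent to $1$ modulo $p^2$ in a suitable basis;
\item[(iii)] for $y\in Z$ and a character $\psi$ of $\Gamma_y$, the determinant of $G_K$ acting on $(\pi^*\rho)_y^\psi$ has finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a stable lattice, and let $Y$ be the geometric cover cut out by $\rho$ modulo $p^2$. Enlarge $K$ so that $Y$, the elements of $\Gamma$ and the points of $Z$ are defined over $K$, and so that $\pi^*\rho$ is trivial modulo $p^2$. The image of $\pi^*\rho$ is then torsion-free. Fix a place $v\mid p$. By Theorem~\ref{thm:LZ}, inertia acts trivially on the fibre at every $x\in Y(K_v)\setminus Z$.

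Suppose that $\pi^*\rho$ is ramified at $y\in Z$. A finite quotient of its image defines a cover $Y'\to Y$ having ramification index $e>1$ at some point $y'\in Y'(\overline K_v)$ above $y$. As $x\in Y(K_v)\setminus Z$ tends to $y$, we may choose points $x'$ above $x$ that tend to $y'$. Each $x'$ is defined over $K_v^{\mathrm{ur}}$, and hence so is $y'$.

Take local parameters $t$ at $y$ over $K_v$ and $t'$ at $y'$ over $K_v^{\mathrm{ur}}$. Write $t=u\,t'^e$ with $u(y')\neq0$. For $x$ close to $y$ we obtain
\[
v(t(x))\equiv v(u(y'))\pmod e .
\]
This is impossible, since $v(t(x))$ takes every sufficiently large integer value. Thus (ii) holds.

For suitable $N$, the curve $Y$ has a smooth projective model over $\cO_K[1/N]$, and $\pi^*\rho$ extends over this model by purity of the branch locus. The fibre at $y\in Z$ is therefore finitely ramified. It has finite inertia images above $p$, by Theorem~\ref{thm:LZ} applied to $Y$. The actions of $G_K$ and $\Gamma_y$ on it commute, and class field theory gives (iii).
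\end{proof}

Now let $\ell\neq p$ be a prime and $\iota:\Qb_p\simeq\Qb_\ell$ a field isomorphism. On a curve over a finite field of characteristic $\ell$, an overconvergent $F$-isocrystal with coefficients in $\Qb_\ell$ is an \emph{$\iota$-companion} of a lisse $\Qb_p$-sheaf if $\iota$ matches their Frobenius polynomials at every closed point.

\begin{theorem}[Lafforgue, Abe]\label{thm:companions}
Let $\LL$ be an irreducible lisse $\Qb_p$-sheaf on such a curve, with determinant of finite order.
\begin{enumerate}
\item[(i)] Its Frobenius eigenvalues are algebraic numbers, of absolute value $1$ at every place not dividing $\ell$, including the archimedean places.
\item[(ii)] For every $\iota$, it has an irreducible $\iota$-companion.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Th\'eor\`eme~VII.6]{Lafforgue} for (i), and \cite[Theorems~4.2.2 and~4.4.1]{Abe} for (ii).
\end{proof}

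Twisting the irreducible constituents by constant characters, we see that every lisse sheaf on such a curve has a semisimple companion. We need two further facts. Semisimple overconvergent $F$-isocrystals are determined by their Frobenius polynomials \cite[Proposition~A.4.1]{Abe}. Restriction of overconvergent $F$-isocrystals to a dense open subset is fully faithful and preserves irreducibility \cite[Theorem~5.2.1 and Proposition~5.3.1]{Ked07}.

\begin{lemma}\label{lem:equivariant}
Let $\pi:Y_0\to X_0$ be a Galois cover of projective curves over $\F_\ell$, with group $\Gamma$ of order prime to $\ell$, \'etale over a dense open subset $U_0$. Let $\LL$ on $U_0$ be as in Theorem~\ref{thm:companions}, and suppose that $\pi^*\LL$ extends to a lisse sheaf on $Y_0$. Then this extension has a $\Gamma$-equivariant $\iota$-companion $V$ on $Y_0$ such that:
\begin{enumerate}
\item[(i)] $V$ has no nonzero proper $\Gamma$-stable sub-$F$-isocrystal;
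\item[(ii)] for $y\in Y_0(\F_\ell)$, the Frobenius polynomials on the $\Gamma_y$-isotypic parts of $V_y$ correspond under $\iota$ to those on the isotypic parts of $(\pi^*\LL)_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be the irreducible companion of $\LL$ on $U_0$, and let $V$ be the semisimple companion of $\pi^*\LL$ on $Y_0$. Over $\pi^{-1}(U_0)$, both $V$ and $\pi^*M$ are semisimple with the same Frobenius polynomials, so they are isomorphic. By full faithfulness the equivariant structure of $\pi^*M$ extends to $V$. A $\Gamma$-stable subobject of $V$ descends to a subobject of $M$, which gives (i).

Let $\gamma\in\Gamma_y$ and $a\geq1$. Apply the same argument to the twist of $Y_0$ over $\F_{\ell^a}$ whose Frobenius is $\gamma F^a$. It shows that the pullbacks of $M$ and $\LL$ extend to companions on the whole twisted curve. The point $y$ is rational on this curve. Hence the traces of $\gamma F^a$ on $V_y$ and on $(\pi^*\LL)_y$ correspond under $\iota$. Fourier inversion on the cyclic group $\Gamma_y$, for all $a$, gives (ii).
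\end{proof}

The last two inputs are needed only to pass from $\Qb_p$ to general pro-$p$ rings.

\begin{theorem}[de Jong \cite{deJong}]\label{thm:deJong}
Let $U_0$ be a curve over a finite field of characteristic different from $p$, and let $L$ be a local field of characteristic $p$. Every continuous representation $\pi_1(U_0)\to\GL_2(L)$ has finite geometric image.
\end{theorem}

\begin{lemma}[{Luo \cite[Lemma~2.7]{Luo}}]\label{lem:luo}
Let $G$ be a topologically finitely generated profinite group, $A$ a pro-$p$ ring, and $\rho:G\to\GL_n(A)$ a continuous representation. Assume that $\rho$ acquires finite image under every continuous local homomorphism from $A$ to the integers of a local field. Then $\rho(G)$ has an open nilpotent subgroup.
\end{lemma}

\section{Equivariant \texorpdfstring{$F$}{F}-isocrystals over the prime field}\label{sec:iso}

Throughout this section $\ell$ is an odd prime and $\cY$ is a smooth projective curve over $\Z_\ell$. A group $\Gamma$ of order less than $\ell$ acts on $\cY$, faithfully on the special fibre. We fix a finite $\Gamma$-stable set $Z$ of disjoint sections. We assume that reduction preserves their stabilizers, and that $\Gamma$ acts freely on the rest of the special fibre.

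Let $E$ be a finite extension of $\Q_\ell$ containing the $|\Gamma|$-th roots of unity, with ring of integers $R$, uniformizer $\varpi$ and residue field $k$. Put $Y=\cY_k$, let $\pi:Y\to X=Y/\Gamma$ be the quotient map, and let $g$ be the genus of $X$. All sheaves and maps in this section are $\Gamma$-equivariant. A subsheaf is \emph{horizontal} if it is stable under the connection.

A convergent $F$-isocrystal on $\cY_{\F_\ell}$ with coefficients in $E$ gives, by GAGA, a vector bundle $V$ with connection on $\cY_E$ and a horizontal $E$-linear isomorphism $\varphi:F^*V\to V$. Here $F^*V$ is formed using local lifts of the Frobenius of $\cY_{\F_\ell}$, glued by Taylor's formula; see \cite{KedNotes}. For $y\in Z$, let $\varphi_y$ be the induced linear automorphism of $V_y$. Let $w_y$ be the number of characters of $\Gamma_y$ that occur in $V_y$.

\begin{theorem}\label{thm:isoclinic}
Let $V$ have rank $n$ and no nonzero proper equivariant sub-$F$-isocrystal. Suppose that
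\begin{equation}\label{eq:unit}
\det(\varphi_y\mid V_y^\psi)\in R^\times\qquad\text{for all $y\in Z$ and all characters $\psi$ of $\Gamma_y$.}
\end{equation}
Then all Newton slopes of $V$ at all closed points are equal, provided that
\begin{enumerate}
\item[(i)] $n=2$ and $g\leq1$, or
\item[(ii)] $2g-2+\sum_{y\in Z/\Gamma}(1-1/w_y)\leq0$.
\end{enumerate}
\end{theorem}

For the rest of the section, $V$ is irreducible in this sense and satisfies \eqref{eq:unit}.

\subsection{Lattices}
A \emph{lattice} is a vector bundle $\cE$ with connection on $\cY_R$ whose generic fibre is $V$. We write $\Eb=\cE/\varpi\cE$. It has degree zero, because $V$ carries a connection in characteristic zero.

Lattices exist. Indeed, by convergence the iterated derivatives of a coherent model of $V$ generate a coherent model. Add its $\Gamma$-translates and take the double dual, which is locally free on the regular surface $\cY_R$.

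The Taylor isomorphisms preserve a lattice and are congruent to $1$ modulo $\ell$. So $F^*\cE$ is defined, and $\varphi(F^*\cE)$ is again a lattice. It has two properties:
\begin{itemize}
\item its reduction is $F^*\Eb$ with the canonical connection, where $F:Y\to Y$ is the $k$-linear Frobenius of degree $\ell$;
\item its fibre along $y\in Z$ is $\varphi_y(\cE_y)$.
\end{itemize}
It is here that we need the ground field to be $\F_\ell$.

For a coherent sheaf $S$ on $Y$, let $m_{y,\psi}(S)$ be the Euler characteristic of the $\psi$-part of the derived fibre of $S$ at $y\in Z$. Put
\[
\widetilde m_{y,\psi}(S)=m_{y,\psi}(S)-\frac{\rk S}{n}\dim V_y^\psi .
\]
These functions are additive in exact sequences and vanish on $\Eb$. Since $F$ is flat, commutes with $\Gamma$ and fixes $y$, we have
\begin{equation}\label{eq:frob}
\deg F^*S=\ell\deg S,\qquad \widetilde m_{y,\psi}(F^*S)=\widetilde m_{y,\psi}(S).
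\end{equation}

Two lattices $\cE,\cE'$ define finite decreasing filtrations by horizontal subsheaves:
\[
A_i=\operatorname{im}(\cE\cap\varpi^i\cE'\to\Eb),\qquad
A'_i=\operatorname{im}(\cE'\cap\varpi^i\cE\to\Eb{}')\qquad(i\in\Z).
\]
Their graded pieces satisfy
\begin{equation}\label{eq:graded}
A_i/A_{i+1}\simeq
\frac{\cE\cap\varpi^i\cE'}{(\varpi\cE\cap\varpi^i\cE')+(\cE\cap\varpi^{i+1}\cE')}
\simeq A'_{-i}/A'_{-i+1}.
\end{equation}

\begin{lemma}\label{lem:filtrations}
With this notation:
\begin{enumerate}
\item[(i)] If $\theta$ is an additive function with $\theta(\Eb)=0$, then
\[
\sum_i\theta(A_i)+\sum_i\theta(A'_i)=0.
\]
\item[(ii)] If $\cE'=\varphi(F^*\cE)$, then $\sum_i\widetilde m_{y,\psi}(A_i)=\sum_i\widetilde m_{y,\psi}(A'_i)=0$.
\item[(iii)] If all $A_i$ are subbundles, then near every point of $Y$ there is a basis $(e_j)$ of $\cE$ such that $(\varpi^{-i_j}e_j)$ is a basis of $\cE'$. The integer $i$ occurs $\rk(A_i/A_{i+1})$ times among the $i_j$.
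\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that $\theta(\Eb{}')=0$ by \eqref{eq:graded}. Summation by parts gives $\sum_i\theta(A_i)=\sum_i i\,\theta(A_i/A_{i+1})$, and likewise for $A'$. Now apply \eqref{eq:graded}.

For (ii), extend $m_{y,\psi}$ additively to coherent sheaves on $\cY_R$ killed by a power of $\varpi$, using lengths in the derived pullback along $y:\operatorname{Spec}R\to\cY_R$. Choose $a$ with $\varpi^a\cE'\subset\cE$. The $\varpi$-adic filtration of $\cE/\varpi^a\cE'$ has graded pieces $\Eb/A_i$ for $i\leq a$. By \eqref{eq:unit},
\[
\sum_{i\leq a}m_{y,\psi}(\Eb/A_i)
=\operatorname{length}\bigl(\cE_y^\psi/\varpi^a\varphi_y\cE_y^\psi\bigr)=a\dim V_y^\psi .
\]
Summing over $\psi$ gives $\sum_{i\leq a}\rk(\Eb/A_i)=an$. Hence $\sum_{i\leq a}\widetilde m_{y,\psi}(\Eb/A_i)=0$. Since $A_i=0$ for $i>a$, this is the assertion for $A$. The assertion for $A'$ follows from (i).

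For (iii), lift local bases of the bundles $A_i/A_{i+1}$ to $\cE\cap\varpi^i\cE'$. Then use \eqref{eq:graded} and Nakayama's lemma.
\end{proof}

\subsection{Semistability}
Write $\chi^\Gamma(S)=\dim H^0(Y,S)^\Gamma-\dim H^1(Y,S)^\Gamma$. For a nonzero vector bundle $P$ on $Y$, define an additive function with values in $\frac1n\Z$ by
\[
\theta_P(S)=\chi^\Gamma(S\otimes P)-\frac{\rk S}{n}\,\chi^\Gamma(\Eb\otimes P).
\]
The choice of $P$ plays the role of a choice of parabolic weights.

\begin{lemma}\label{lem:theta}
The function $\theta_P$ has the following properties.
\begin{enumerate}
\item[(i)] There are rational numbers $c_{y,\psi}$, depending on $P$, such that
\[
\theta_P(S)=\frac{\rk P}{|\Gamma|}\deg S+\sum_{y,\psi}c_{y,\psi}\,\widetilde m_{y,\psi}(S).
\]
In particular $\theta_P$ does not depend on the lattice.
\item[(ii)] If $T$ is a torsion sheaf, then $\theta_P(T)\geq0$. The inequality is strict if $T$ is nonzero and carries a connection.
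\end{enumerate}
\end{lemma}
\begin{proof}
For a vector bundle $W$, the colength of $\pi^*((\pi_*W)^\Gamma)$ in $W$ is a linear combination of the $m_{y,\psi}(W)$ with fixed coefficients. By Riemann--Roch on $X$, the difference $\chi^\Gamma(W)-\deg W/|\Gamma|$ is therefore linear in $\rk W$ and the $m_{y,\psi}(W)$. Apply this to $S\otimes P$ and $\Eb\otimes P$, and recall that $\deg\Eb=0$. This gives (i) for vector bundles, and resolutions give the general case.

In (ii) we have $\theta_P(T)=\dim H^0(T\otimes P)^\Gamma\geq0$. Suppose that $T\neq0$ has a connection. After extending $k$, choose a rational point $y$ of its support, and a parameter $t$ at $y$ on which $\Gamma_y$ acts by a character. This character is faithful. The annihilator $(t^b)$ of the stalk $T_y$ is stable under $d/dt$, so $\ell$ divides $b$. Hence there is a $\Gamma_y$-eigenvector $u\in(T\otimes P)_y$ with $t^{\ell-1}u\neq0$. Since $|\Gamma_y|<\ell$, one of the nonzero vectors $t^ju$ is invariant.
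\end{proof}

Call a lattice $\cE$ \emph{$P$-semistable} if $\theta_P(S)\leq0$ for all horizontal $S\subset\Eb$. The next proof is Langton's method \cite{Langton}.

\begin{lemma}\label{lem:langton}
For every $P$ there is a $P$-semistable lattice.
\end{lemma}
\begin{proof}
Write $\theta=\theta_P$. By additivity, the subobjects on which $\theta$ attains its maximum are closed under sums and intersections.

First consider the generic fibre. A horizontal subsheaf $W\subset V$ is a subbundle of degree zero. Let $\theta(W)$ be the value of $\theta$ on the reduction of a lattice in $W$. By Lemma~\ref{lem:theta}(i), it depends only on $\rk W$ and the numbers $\dim W_y^\psi$. Let $W_0$ be the smallest $W$ maximizing $\theta$. Then $\varphi(F^*W_0)$ is a maximizer of the same rank, so it equals $W_0$. By irreducibility $W_0$ is $0$ or $V$. Thus $\theta(W)\leq0$ for all $W$.

Now suppose that no lattice is $P$-semistable. For a lattice $\cE$, let $h(\cE)>0$ be the maximum of $\theta$ on horizontal subsheaves of $\Eb$. It exists because $\chi^\Gamma(S\otimes P)\leq\dim H^0(\Eb\otimes P)$. Maximizers are subbundles by Lemma~\ref{lem:theta}(ii), so there is a smallest one.

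Starting from any lattice $\cE_0$, let $S_i\subset\Eb_i$ be this smallest maximizer. Put $Q_i=\Eb_i/S_i$ and $\cE_{i+1}=\ker(\cE_i\to Q_i)$. There are exact sequences
\[
0\longrightarrow Q_i\xrightarrow{\ \varpi\ }\Eb_{i+1}\longrightarrow S_i\longrightarrow0 .
\]
Horizontal subsheaves of $Q_i$ have $\theta\leq0$. Therefore $h(\cE_{i+1})\leq h(\cE_i)$, and in case of equality $S_{i+1}$ surjects onto $S_i$. After dropping finitely many terms, we may assume that $h(\cE_i)$ and $\rk S_i$ are constant. Then $S_{i+1}\to S_i$ is an isomorphism, and hence so is $\varpi:Q_i\to Q_{i+1}$.

It follows that $\cE_i=\varpi^i\cE_0+\cE_a$ for $i\leq a$. Thus the sheaves $\cE_0/\cE_a$ form a compatible system of vector bundles on the schemes $\cY_{R/\varpi^a}$. By Grothendieck's existence theorem they come from a quotient bundle of $\cE_0$. Its kernel is horizontal and reduces to $S_0$. The generic fibre $W$ of this kernel has $\theta(W)=h(\cE_0)>0$, a contradiction.
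\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose that some $P$ has the following property.
\begin{enumerate}
\item[$(*)$] For every $P$-semistable lattice $\cE$ and every finite chain of subsheaves of $\Eb$, horizontal or not, there is a nonzero vector bundle $P'$ such that $\theta_{P'}\leq0$ on all members of the chain.
\end{enumerate}
Then all Newton slopes of $V$ at all closed points are equal.
\end{proposition}
\begin{proof}
Let $\cE$ be $P$-semistable, put $\cE'=\varphi(F^*\cE)$, and form the filtrations $A$ and $A'$. The $A'_i$ are horizontal in $F^*\Eb$. By Cartier descent, $A'_i=F^*S_i$ for a chain of subsheaves $S_i\subset\Eb$. Choose $P'$ for this chain.

By Lemma~\ref{lem:filtrations}(ii) and \eqref{eq:frob}, the local terms in Lemma~\ref{lem:theta}(i) sum to zero, both over the $A_i$ and over the $S_i$. Applying Lemma~\ref{lem:filtrations}(i) to the degree, we get
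\begin{equation}\label{eq:key}
\frac{|\Gamma|}{\rk P}\sum_i\theta_P(A_i)=\sum_i\deg A_i
=-\ell\sum_i\deg S_i=-\frac{\ell\,|\Gamma|}{\rk P'}\sum_i\theta_{P'}(S_i)\geq0 .
\end{equation}
Every term on the left is at most zero, so $\theta_P(A_i)=0$ for all $i$. Consequently $\theta_P\leq0$ on the horizontal subsheaves of each $A_i/A_{i+1}$. By \eqref{eq:graded}, $\Eb{}'$ is a successive extension of these quotients. Hence $\cE'$ is $P$-semistable.

Take $\cE$ as in Lemma~\ref{lem:langton}. By induction, all the lattices $\cE^{(a)}=\varphi^a(F^{a*}\cE)$ are $P$-semistable. Form the filtrations for the pair $\cE,\cE^{(a)}$. All terms in Lemma~\ref{lem:filtrations}(i) for $\theta_P$ are at most zero, so they all vanish. The saturation of $A_i$ is horizontal, and Lemma~\ref{lem:theta}(ii) shows that it equals $A_i$. By Lemma~\ref{lem:filtrations}(iii), the elementary divisors of $\cE^{(a)}$ relative to $\cE$ are the same at every point.

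Let $z$ be a closed point of $\cY_{\F_\ell}$ of degree $d$, with linear Frobenius $\varphi_z$. Along an unramified lift of $z$, the fibre of $\cE^{(ad)}$ is $\varphi_z^a(\cE_z)$. The valuations of the eigenvalues of $\varphi_z$ are the limits of $1/a$ times the valuations of the elementary divisors of $\varphi_z^a$. Hence the Newton polygon of $V$ is constant.

A convergent $F$-isocrystal with constant Newton polygon has a unique slope filtration by sub-$F$-isocrystals; see \cite{KatzSlope} and \cite[Corollary~4.2]{KedNotes}. By uniqueness this filtration is stable under $E$ and $\Gamma$. By irreducibility it has only one step.
\end{proof}

\subsection{The choice of weights}
It remains to verify $(*)$. For a subbundle $S\subset\Eb$, the connection induces an $\cO_Y$-linear map
\[
\beta_S:S\longrightarrow(\Eb/S)\otimes\Omega_Y ,
\]
which vanishes exactly when $S$ is horizontal.

\begin{proof}[Proof of Theorem~\ref{thm:isoclinic}\textup{(i)}]
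Take $P=\cO_Y\otimes_kk[\Gamma]$, so that $\theta_P=\deg$. Let $\cE$ be $P$-semistable, and consider a chain in $\Eb$. By Lemma~\ref{lem:theta}(ii), its members of rank zero or two satisfy $\theta_{P'}\leq0$ for every $P'$. Its members of rank one, if any, lie in a single line subbundle $L$. So it suffices to find $P'$ with $\theta_{P'}(L)\leq0$.

If $L$ is horizontal, take $P'=P$. Otherwise put $Q=\Eb/L$ and take $P'=L^{-1}\otimes\Omega_Y$. Then $\chi^\Gamma(L\otimes P')=\chi^\Gamma(\Omega_Y)=g-1$. The map $\beta_L$ is a nonzero section of the line bundle $(\pi_*(Q\otimes P'))^\Gamma$ on $X$, so $\chi^\Gamma(Q\otimes P')\geq1-g$. Therefore
\[
\theta_{P'}(L)=\tfrac12\bigl(\chi^\Gamma(L\otimes P')-\chi^\Gamma(Q\otimes P')\bigr)\leq g-1\leq0 .
\]
Thus $(*)$ holds, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isoclinic}\textup{(ii)}]
Let $D_1,\dots,D_r$ be the $\Gamma$-orbits in $Z$, viewed as reduced divisors on $Y$. Choose $y_s\in D_s$, and let $e_s=|\Gamma_{y_s}|$ and $w_s=w_{y_s}$. For a vector bundle $W$, let $\mu_s(W,j)$ be the dimension of the $\Gamma_{y_s}$-invariants in the fibre of $W(-jD_s)$ at $y_s$. As $j$ runs from $0$ to $e_s-1$, these numbers are the multiplicities of the characters of $\Gamma_{y_s}$ in the fibre of $W$. Hence the set
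\[
J_s=\{0\leq j<e_s:\mu_s(\Eb,j)\neq0\}
\]
has $w_s$ elements. For $\mathbf j\in\prod_sJ_s$ put $P_{\mathbf j}=\cO_Y(-\sum_sj_sD_s)$, and let $P=\bigoplus_{\mathbf j}P_{\mathbf j}$.

We claim that
\begin{equation}\label{eq:twist}
\theta_P(W\otimes\Omega_Y)\leq\theta_P(W)
\end{equation}
whenever $W$ is a subbundle of a quotient bundle of $\Eb$. The cover $\pi$ is tame, so $\Omega_Y(\sum_sD_s)$ is the pullback of a line bundle of degree $2g-2+r$ on $X$. This gives
\[
\chi^\Gamma(W\otimes\Omega_Y\otimes P_{\mathbf j})-\chi^\Gamma(W\otimes P_{\mathbf j})
=(2g-2+r)\rk W-\sum_s\mu_s(W,j_s).
\]
Every character occurring in $W$ at $y_s$ also occurs in $\Eb$. So the mean of $\mu_s(W,j)$ over $j\in J_s$ is $\rk W/w_s$. The mean of the right side over $\mathbf j$ is therefore
\[
\rk W\cdot\Bigl(2g-2+\sum_s\bigl(1-\tfrac1{w_s}\bigr)\Bigr)\leq0 ,
\]
which proves \eqref{eq:twist}.

Let $\cE$ be $P$-semistable. Among all subsheaves of $\Eb$, let $S$ be the largest one maximizing $\theta_P$. It is a subbundle by Lemma~\ref{lem:theta}(ii). Quotients of $S$ have $\theta_P\geq0$, and nonzero subsheaves of $\Eb/S$ have $\theta_P<0$. If $\beta_S\neq0$, write the saturation of its image as $W\otimes\Omega_Y$ with $W\subset\Eb/S$. Then
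\[
0\leq\theta_P(\operatorname{im}\beta_S)\leq\theta_P(W\otimes\Omega_Y)\leq\theta_P(W)<0,
\]
which is absurd. So $S$ is horizontal, and $\theta_P(S)\leq0$. Thus $(*)$ holds with $P'=P$, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:higher} and their corollaries}\label{sec:proofs}

\begin{proposition}\label{prop:field}
Let $U$ be a curve of genus $g$ over $K$, and let $\rho:\pi_1(U)\to\GL_n(\Qb_p)$ be geometrically irreducible and of unramified type. Assume either that $n=2$ and $g\leq1$, or that the hypotheses of Theorem~\ref{thm:higher} hold. Then $\rho$ has finite geometric image.
\end{proposition}
\begin{proof}
Enlarge $K$ and choose $\pi:Y\to X$, $\Gamma$ and $Z$ as in Lemma~\ref{lem:cover}. The local monodromy of $\rho$ at $\pi(y)$ is the action of $\Gamma_y$ on $(\pi^*\rho)_y$.

Choose a sufficiently large prime $\ell$ that splits completely in $K$, and a place $v\mid\ell$. Then $Y$, $\Gamma$ and $Z$ have a model over $\cO_{K_v}=\Z_\ell$ as in Section~\ref{sec:iso}, and $\pi^*\rho$ extends over it. By Lemmas~\ref{lem:reduction} and~\ref{lem:solvable}, the restriction $\LL$ of $\rho$ to the special fibre $U_0$ has the same geometric image as $\rho$, and has determinant of finite order.

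Fix $\iota:\Qb_p\simeq\Qb_\ell$, and let $V$ be the equivariant companion of Lemma~\ref{lem:equivariant}. It is defined over some finite extension $E$ of $\Q_\ell$. By Lemmas~\ref{lem:cover}(iii) and~\ref{lem:equivariant}(ii), the determinants in \eqref{eq:unit} are roots of unity. Lemma~\ref{lem:equivariant}(ii) also shows that $w_y$ is the number of distinct eigenvalues of the local monodromy of $\rho$ at $\pi(y)$. So Theorem~\ref{thm:isoclinic} applies, and $V$ has a single slope. This slope is zero, since $\det\LL$ has finite order.

Let $\alpha$ be a Frobenius eigenvalue of $\pi^*\LL$ at a closed point. As $\iota$ was arbitrary, $\alpha$ is a unit at every place above $\ell$. By Theorem~\ref{thm:companions}(i) it has absolute value $1$ at all other places, so it is a root of unity by Kronecker's theorem. It is congruent to $1$ modulo $p^2$, and hence $\alpha=1$.

By Chebotarev's theorem, the monodromy group of $\pi^*\LL$ consists of unipotent matrices. It is a normal subgroup of the irreducible monodromy group of $\LL$, so it is trivial by Kolchin's theorem. Thus $\LL$ has finite monodromy, and $\rho$ has finite geometric image.
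\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher} and Corollary~\ref{cor:three}]
By Proposition~\ref{prop:field}, the geometric image is a finite normal subgroup of the image of $\rho$. Its centralizer in the image has finite index, and consists of scalars by Schur's lemma. Since $\det\rho$ has finite order, this centralizer is finite. The theorem follows. In the corollary we have $r=3$ and $w_s\leq3$, so the required inequality holds.
\end{proof}

We use the following theorem of Goldman \cite{Goldman}; see also \cite{HL}. \emph{An irreducible representation into $\SL_2(\mathbf C)$ of the fundamental group of a compact Riemann surface of genus two is isomorphic to its pullback under the hyperelliptic involution.}

\begin{lemma}\label{lem:genus-two}
Let $X$ be a proper curve of genus two over $K$, and let $\rho:\pi_1(X)\to\GL_2(\Qb_p)$ be geometrically irreducible and of unramified type. Then $\rho$ has finite geometric image.
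\end{lemma}
\begin{proof}
The abelianization of $\pi_1(X_{\overline K})$ is $\widehat\Z^4$. So the geometric restriction of the finite-order character $\det\rho$ has a square root of finite order. After enlarging $K$ and twisting by a finite-order character, we may assume that the geometric image lies in $\SL_2$.

Let $\sigma$ be the hyperelliptic involution. Apply Goldman's theorem through an abstract isomorphism $\Qb_p\simeq\mathbf C$. Since the topological fundamental group is dense in $\pi_1(X_{\overline K})$, the representations $\rho$ and $\sigma^*\rho$ are geometrically isomorphic. By Schur's lemma they differ by a character of $G_K$, which has finite order by comparison of determinants. Enlarging $K$ again, we get $\sigma^*\rho\simeq\rho$.

Let $X^\circ\to U'\subset\PP^1_K$ be the \'etale locus of the hyperelliptic cover, and spread it out over $\cO_K[1/N]$. Over an algebraically closed field, an invariant irreducible representation of a subgroup of index two extends to the whole group. Applied to the fundamental groups of these models, this extends $\rho|_{X^\circ}$ to a finitely ramified, geometrically irreducible representation of $\pi_1(U')$. The extension is of unramified type by Theorem~\ref{thm:LZ}. Proposition~\ref{prop:field} now applies with $g=0$.
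\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho_L$ be the specialization of $\rho$ along a continuous local homomorphism from $A$ to the integers of a local field $L$. It is of unramified type, and we claim that it has finite geometric image.

If $L$ has characteristic $p$, this follows from Lemma~\ref{lem:reduction} and Theorem~\ref{thm:deJong}. Suppose that $L$ has characteristic zero. If $\rho_L$ is geometrically reducible over $\Qb_p$, then its geometric image is solvable, and Lemma~\ref{lem:solvable} applies. Otherwise apply Proposition~\ref{prop:field} in case (i), and Lemma~\ref{lem:genus-two} in case (ii).

The group $\pi_1(U_{\overline K})$ is topologically finitely generated. By Lemma~\ref{lem:luo}, the geometric image of $\rho$ has an open nilpotent subgroup. It is therefore finite by Lemma~\ref{lem:solvable}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rational}]
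We may assume that the point $x$ of Definition~\ref{def:type} is rational. Let $C$ be the intersection of $U$ with a general $K$-line through $x$. By Zariski's theorem, $\pi_1(C_{\overline K})\to\pi_1(U_{\overline K})$ is surjective. So $\rho$ and $\rho|_C$ have the same image and the same geometric image. The latter is finite by Theorem~\ref{thm:main}. Since $\det\rho|_C$ has finite order, Schur's lemma shows that the whole image is finite, as in the proof of Theorem~\ref{thm:higher}.
\end{proof}

\end{document}
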